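# Logarithmic light cones and exact transport exponents for quasi-periodic Schrödinger operators with Liouville frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an analytic one-frequency Schrödinger operator with positive Lyapunov exponent $L$ and acceleration $\omega$. Let $\beta$ be the exponential Liouville rate of the frequency, and let $b$ be the infimum of $L/(2\omega)$ over the spectrum. If $\beta<b$, we prove that the $p$-th position moment is $O((\log t)^p)$, uniformly in the phase and without time averaging. If $\beta\ge b$, the upper transport exponent is at most $1-b/\beta$. The logarithmic rate, the threshold and the exponent are all attained. For the supercritical almost Mathieu operator, the upper transport exponent equals $(1-\log\lambda/\beta)_+$ for almost every phase and $(1-\log\lambda/(2\beta))_+$ for generic phases.

## 1. Introduction

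Let $V:\mathbb T\to\mathbb R$ be real-analytic, let $\alpha$ be irrational, and let
$$(H_\theta u)(x)=u(x+1)+u(x-1)+V(\theta+x\alpha)u(x)$$
act on $\ell^2(\mathbb Z)$. The spectrum $\Sigma$ is independent of $\theta$ and is purely essential. **We assume throughout that the Lyapunov exponent $L(E)$ is positive on $\Sigma$.**

Write $\|\cdot\|$ for the distance to $\mathbb Z$, let $q_k$ be the continued fraction denominators of $\alpha$, and put
$$\beta=\beta(\alpha)=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k}=\limsup_{n\to\infty}\frac{-\log\|n\alpha\|}{n}.$$
For a finitely supported unit vector $\phi$ and $p>0$, set
$$P_\theta(R,t)=\sum_{|x|\ge R}|(e^{-itH_\theta}\phi)(x)|^2,\qquad M_{\theta,p}(t)=\sum_x|x|^p|(e^{-itH_\theta}\phi)(x)|^2 .$$
A tilde denotes the Abel average $\tilde g(T)=\frac2T\int_0^\infty e^{-2t/T}g(t)\,dt$. For $\phi=\delta_0$, the upper transport exponents are
$$\sigma_\theta(p)=\limsup_{t\to\infty}\frac{\log M_{\theta,p}(t)}{p\log t},\qquad \tilde\sigma_\theta(p)=\limsup_{T\to\infty}\frac{\log \tilde M_{\theta,p}(T)}{p\log T}.$$
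They satisfy $0\le\tilde\sigma_\theta(p)\le\sigma_\theta(p)\le1$.

### Previous results

*Upper bounds.* Bradshaw, de Jong, Liu, Wang, Wang and Yang [B+] proved the following bounds, with an absolute constant $C_0\ge5$.

| Lower bound on $\Vert n\alpha\Vert$, $n\ge1$ | Upper bound on $\sup_\theta\tilde M_{\theta,p}(T)$ |
|---|---|
| $c\,n^{-\gamma}$ | $(\log T)^{pC_0\gamma+\varepsilon}$ |
| $c\,e^{-\kappa(\log n)^\gamma}$, $\gamma>1$ | $\exp\big(p\kappa(C_0+\varepsilon)^\gamma(\log\log T)^\gamma\big)$ |
| $c\,e^{-\kappa n^\gamma}$, $\gamma<1/C_0$ | $\exp\big(p(\log T)^{C_0\gamma+\varepsilon}\big)$ |

All these frequencies have $\beta=0$. The bounds quantify the $T^\varepsilon$ estimates of Damanik and Tcheremchantsev [DT1, DT2]. For Diophantine $\alpha$ the best known bound is $(\log t)^{p+\varepsilon}$; see [SS, L1, L+] and the summary in [LW]. For arbitrary irrational $\alpha$, Jitomirskaya and Powell [JP] obtained $(\log T)^{2p+\varepsilon}$ along a sequence of times.

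*Lower bounds.* Liu and Wang [LW] proved a lower bound $c(\log T)^p$ along a sequence of times. It holds for even $V$ under a localization hypothesis ("reflective SULE"), and for the supercritical almost Mathieu operator with Diophantine $\alpha$. Put $L_*=\min_\Sigma L$. Jitomirskaya and Zhang [JZ] proved $\tilde\sigma_\theta(p)\ge1-CL_*/\beta$. Haeming [H] obtained $C=3$ when $\beta>6L_*$.

### New results

Let $\omega(E)$ be Avila's acceleration (see §2). It is a bounded positive integer on $\Sigma$. Define
$$b=\inf_{E\in\Sigma}\frac{L(E)}{2\omega(E)}>0 .$$
Call $\theta$ *nonresonant* if $\inf_{j\in\mathbb Z}e^{\eta|j|}\|2\theta+j\alpha\|>0$ for every $\eta>0$. Almost every phase is nonresonant.

**Theorem 1.** *The following hold with constants independent of $\theta$.*

1. *If $\beta<b$ and $0<\mu<(b-\beta)/2$, then $P_\theta(R,t)\le C(1+t)^3e^{-\mu R}$ for all $R,t\ge0$. Consequently*
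$$\limsup_{t\to\infty}\frac{\sup_\theta M_{\theta,p}(t)}{(\log t)^p}\le\Big(\frac6{b-\beta}\Big)^p .$$
2. *If $\beta\ge b$ and $\varepsilon>0$, then $M_{\theta,p}(t)\le C(1+t)^{p(1-b/\beta)+\varepsilon}$.*
3. *For every irrational $\alpha$, $\ \liminf_{t\to\infty}(\log t)^{-p}\sup_\theta M_{\theta,p}(t)<\infty$.*

*If $V$ is even and $\theta$ is nonresonant, then (1) and (2) hold for that phase with $b$ replaced by $2b$, and with $C$ depending on $\theta$. All statements also hold for Abel averages.*

Thus all three bounds of [B+] improve to $C(\log T)^p$. This bound holds for every frequency with $\beta=0$, and for exponentially Liouville frequencies with $\beta<b$. It also removes the $\varepsilon$ in the Diophantine case.

The remaining statements take $\phi=\delta_0$.

**Theorem 2.** *If $V$ is even and $\beta<b$, then for all large $T$,*
$$c(\log T)^p\le\sup_\theta\tilde M_{\theta,p}(T)\le C(\log T)^p .$$

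**Theorem 3.** *Let $0<\beta\le\infty$.*

1. *For every $\theta$ and $p>0$, $\ \tilde\sigma_\theta(p)\ge1-L_*/\beta$.*
2. *If $V$ is even, there is a dense $G_\delta$ set of phases on which $\tilde\sigma_\theta(p)\ge1-L_*/(2\beta)$ for all $p>0$.*

**Corollary 4.** *Let $V$ be even with $\omega\equiv1$ on $\Sigma$, and let $\beta>0$. Then for all $p>0$,*
$$\sigma_\theta(p)=\tilde\sigma_\theta(p)=\begin{cases}\big(1-L_*/\beta\big)_+&\text{for every nonresonant }\theta,\\[2pt] \big(1-L_*/(2\beta)\big)_+&\text{for a dense }G_\delta\text{ set of }\theta.\end{cases}$$
*For every phase, both exponents lie between these two values. This applies to the almost Mathieu potential $V(\theta)=2\lambda\cos2\pi\theta$, $\lambda>1$, with $L_*=\log\lambda$.*

In §7 we show that the exponents in Theorem 1 are attained for every value of the acceleration. We also remove the factor $2$ from the packing dimension bound of Jitomirskaya, Liu and Tcheremchantsev [JLT].

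The thresholds in Corollary 4 agree with the known spectral transitions of the almost Mathieu operator. These occur at $\log\lambda=\beta$ for typical phases [AYZ, JL] and at $\log\lambda=2\beta$ for completely resonant phases [L2].

**Method.** We use no large deviation or discrepancy estimates. We find large transfer matrices by interpolation along the orbit, an idea from [J, AJ]. The acceleration plays the role of the degree, as in [HS]. An inequality for Weyl solutions, in the spirit of [KKL], then shows that a transfer matrix of norm $\Lambda$ delays the particle for a time of order $\Lambda$. Theorem 3 uses periodic approximation, as do [La, JZ, H], but follows a Bloch wave up to times of order $q_{k+1}$.

## 2. Preliminaries

Let
$$A(E,\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix},\qquad A_n(E,\theta)=A(E,\theta+n\alpha)\cdots A(E,\theta+\alpha).$$
For a sequence $u$ write $U(x)=(u(x+1),u(x))^{\mathsf T}$. The vectors $\Psi$ and $F$ are formed in the same way from $\psi$ and $f$. Solutions of $H_\theta u=Eu$ satisfy $U(x+n)=A_n(E,\theta+x\alpha)U(x)$.

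For real $E$ and small $|y|$, put
$$L(E,y)=\inf_n\frac1n\int_{\mathbb T}\log\|A_n(E,\theta+iy)\|\,d\theta,\qquad \omega(E)=\lim_{y\downarrow0}\frac{L(E,y)-L(E,0)}{2\pi y}.$$
Here $L(E,0)=L(E)$, and $L(E,\cdot)$ is even and convex. Convexity shows that $\omega$ is bounded on $\Sigma$. We use three known facts.

**(F1)** $L$ is continuous [BJ]. By the Thouless formula, $L$ is concave on each gap of $\Sigma$ and increases away from the convex hull of $\Sigma$. Hence $L\ge L_*>0$ on $\mathbb R$.

**(F2)** $\omega(E)$ is a nonnegative integer. When $L(E)>0$, it vanishes exactly when $E\notin\Sigma$ [A]. In particular $L_*\ge2b$.

**(F3)** Given $E_0$, $y$ and $\eta>0$, there is $C$ such that
$$\|A_n(E,\theta\pm iy)\|\le Ce^{n(L(E_0,y)+\eta)}$$
for all $n$, all real $\theta$, and all $E$ near $E_0$. This remains true if $\alpha$ is replaced by any sufficiently close real number.

Indeed, the uniform subadditive ergodic theorem [F] gives the strict inequality with $C=1$ at $E_0$ for one large $n$. That inequality is an open condition, and submultiplicativity gives (F3).

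Let $\check V(\vartheta)=V(-\vartheta)$. Conjugation by $\operatorname{diag}(1,-1)$ transposes $A$. Hence, also for complex $\vartheta$,
$$\|A_n^{\check V}(E,-\vartheta-(n+1)\alpha)\|=\|A_n^V(E,\vartheta)\|. \tag{2.1}$$
Finally, we recall that
$$\|q_k\alpha\|<1/q_{k+1},\qquad \|j\alpha\|>1/(2q_k)\quad\text{for }0<|j|<q_k. \tag{2.2}$$

## 3. Large transfer matrices

For $q_k<N\le q_{k+1}$ define
$$h(N)=\frac1{q_k}\log\frac{q_{k+1}}N .$$
Then $h(q_k)=0$ and $\limsup_N h(N)\le\beta$. Let
$$\Pi_N(\vartheta)=\prod_{l=0}^{N-1}|2\sin\pi(\vartheta+l\alpha)|,$$
and let $\Pi_N^*(\vartheta)$ be this product with one smallest factor omitted.

**Lemma 5.** *Let $q=q_k<N\le q'=q_{k+1}$. As $N\to\infty$, uniformly in $\vartheta$:*

(a) *$\Pi_N(\vartheta)\le e^{o(N)}$, and the same holds with any one factor omitted;*

(b) $\log\Pi_N^*(\vartheta)\ge-Nh(N)-o(N)$;

(c) $\log\Pi_N(\vartheta)\ge\frac{2N}q\log\min_{0\le l<N}\|\vartheta+l\alpha\|-o(N)$.

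*Proof.* For $0<\delta<1$ let $g_\delta(x)=\log\max(|2\sin\pi x|,\delta)$. Then
$$g_\delta(x)-\log^+(\delta/\|x\|)\le\log|2\sin\pi x|\le g_\delta(x).$$
The Birkhoff averages of $g_\delta$ converge uniformly to $\int g_\delta$. This integral is nonnegative and tends to $0$ with $\delta$. This proves (a).

For (b) and (c), put $x_l=\vartheta+l\alpha$. We must bound the sum of $\log^+(\delta/\|x_l\|)$.

First consider the points with $\|x_l\|\ge1/(4q)$. Split the indices into at most $2N/q$ blocks of at most $q$ consecutive integers. By (2.2), the points in a block are $1/(2q)$-separated. So each block contributes at most $2\sum_{i\ge1}\log^+(4q\delta/i)\le8q\delta$. The total is at most $16\delta N$.

The indices of the points with $\|x_l\|<1/(4q)$ differ by at least $q$. If there are $r+1$ such points, then $r\le N/q$ and $r+1\le2N/q$. Letting $\delta\to0$ gives (c).

For (b), note that all $N$ points are $1/(2q')$-separated. After the point closest to $0$ is removed, the $i$-th closest remaining point is at distance at least $i/(4q')$ from $0$. If $r\ge1$, the $r$ remaining near points therefore contribute at most
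$$\sum_{i=1}^r\log\frac{4q'}i\le r\log\frac{4eq'}r\le\frac Nq\log\frac{4eqq'}N=Nh(N)+o(N).\qquad\square$$

**Lemma 6.** *Let $K,\varepsilon>0$ and $s\in\{1,2\}$. For all large $N$ and every $E\in[-K,K]$, there is $n$ with $1\le n<N$ and the following property. If the list $\vartheta_1,\dots,\vartheta_{sN}$ consists of $s$ orbit segments of the form $(\vartheta+l\alpha)_{0\le l<N}$, then*
$$\max_j\|A_n(E,\vartheta_j)\|\ \ge\ e^{(sb-\varepsilon)N}\,\min_j\prod_{l\ne j}|2\sin\pi(\vartheta_j-\vartheta_l)| .$$

*Proof.* We may assume that the $\vartheta_j$ are distinct in $\mathbb T$. By compactness it suffices to treat $E$ near a fixed $E_0$.

Choose $\rho\in(0,1)$ with
$$2\rho\,\omega(E_0)<s,\qquad \rho L(E_0)>sb-\varepsilon .$$
If $E_0\in\Sigma$, take $\rho$ slightly below $s/(2\omega(E_0))$. Otherwise take $\rho$ slightly below $1$ and use (F1) and (F2). By the definition of $\omega$, we can then choose small $y,\eta>0$ such that
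$$\rho\big(L(E_0,y)+\eta\big)-\pi sy<\rho\big(L(E_0)-\eta\big),\qquad \rho\big(L(E_0)-\eta\big)>sb-\varepsilon. \tag{3.1}$$
Restrict $E$ to a neighbourhood of $E_0$ on which (F3) holds and $L(E)\ge L(E_0)-\eta$. Put $n=\lfloor\rho N\rfloor$.

Define $\mathcal A(e^{2\pi i\vartheta})=A_n(E,\vartheta)$. This function is holomorphic near the annulus $\Omega=\{e^{-2\pi y}\le|w|\le e^{2\pi y}\}$. Put
$$w_j=e^{2\pi i\vartheta_j},\qquad Q(w)=w^{-\lfloor sN/2\rfloor}\prod_j(w-w_j).$$
For $r\neq1$, the function $\log|r-e^{2\pi i\vartheta}|$ is continuous with mean $\log^+r$. Unique ergodicity therefore gives
$$|Q|=e^{\pi syN+o(N)}\quad\text{on both circles of }\partial\Omega .$$
On $|w|=1$, Lemma 5(a) bounds $|Q(w)|$ and $|Q(w)/(w-w_j)|$ by $e^{o(N)}$. These estimates are uniform in the choice of segments.

By the residue theorem, for $|w|=1$,
$$\mathcal A(w)=\sum_j\frac{Q(w)}{(w-w_j)Q'(w_j)}\mathcal A(w_j)+\frac{Q(w)}{2\pi i}\int_{\partial\Omega}\frac{\mathcal A(\zeta)\,d\zeta}{Q(\zeta)(\zeta-w)} .$$
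Also $\max_{|w|=1}\|\mathcal A(w)\|\ge e^{nL(E)}$. Hence
$$e^{\rho(L(E_0)-\eta)N}\le e^{o(N)}\left(\frac{\max_j\|\mathcal A(w_j)\|}{\min_j|Q'(w_j)|}+e^{(\rho(L(E_0,y)+\eta)-\pi sy)N}\right).$$
The first inequality in (3.1) makes the last term negligible. The second then gives the claim, since $|Q'(w_j)|=\prod_{l\ne j}|2\sin\pi(\vartheta_j-\vartheta_l)|$. $\square$

In the rest of §§3–4 we treat two cases together.

- **Case $s=1$:** $\theta$ is arbitrary, and all estimates are uniform in $\theta$.
- **Case $s=2$:** $V$ is even, and $\theta$ is a fixed nonresonant phase.

An integer interval $[a,a']$ is a *$\Lambda$-barrier at $E$* if
$$\|A_{y-x}(E,\theta+x\alpha)\|\ge\Lambda\quad\text{for some integers }a\le x<y\le a'-2 .$$

**Proposition 7.** *Let $K,\varepsilon>0$. For all large $N$ and $k$, and all $E\in[-K,K]$:*

(a) *$[0,2N]$ is an $e^{(sb-h(N)-\varepsilon)N}$-barrier;*

(b) *$[a,a+2q_k]$ is an $e^{(sb-\varepsilon)q_k}$-barrier whenever $0\le a\le q_{k+1}e^{-\varepsilon q_k}$.*

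*Proof.* Consider $[a,a+2N]$, with $a=0$ in (a) and $N=q_k$ in (b). It suffices to prove both statements with $3\varepsilon$ in place of $\varepsilon$ in the size of the barrier.

If $s=1$, apply Lemma 6 to the points $\theta+(a+l)\alpha$, $0\le l<N$. The products that occur are $\Pi_N^*(-j\alpha)$. Lemma 5(b) and $h(q_k)=0$ give both claims.

If $s=2$, add the points $-\theta-(a+l+n+1)\alpha$, $0\le l<N$. By (2.1), this does not change the maximum of $\|A_n\|$. Each product acquires an extra factor
$$X=\Pi_N\big(2\theta+(2a+n+1+j)\alpha\big),\qquad0\le j<N .$$
It remains to show that $X\ge e^{-\varepsilon N-o(N)}$.

Let $d(R)=\min_{0\le i\le R}\|2\theta+i\alpha\|$. Every argument occurring in $X$ is at distance at least $d(2a+3N)$ from $\mathbb Z$. Nonresonance gives $d(R)\ge e^{-o(R)}$. Write $q=q_k$ and $q'=q_{k+1}$. Subtracting multiples of $q$ from $i$ and using (2.2), we obtain
$$d(3q+R)\ge d(3q)-R/q'\ge e^{-o(q)}\qquad\text{for integers }0\le R\le3q'e^{-\varepsilon q}. \tag{3.2}$$

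In (b), Lemma 5(b) and (3.2) give $X\ge e^{-o(q)}d(3q+2a)\ge e^{-o(q)}$.

In (a), choose $k$ with $q<N\le q'$. If $h(N)\le\varepsilon$, Lemma 5(b) gives $X\ge e^{-\varepsilon N-o(N)}d(3N)$, which suffices. If $h(N)>\varepsilon$, then $N<q'e^{-\varepsilon q}$. Now (3.2) gives $d(3N)\ge e^{-o(q)}$, and Lemma 5(c) gives $X\ge e^{-o(N)}$. $\square$

## 4. Proof of Theorem 1

**Lemma 8.** *Let $\tau>0$, $u=(H_\theta-E-i/\tau)^{-1}\delta_0$ and $S(a)=\sum_{x\ge a}|u(x)|^2$. If $a\ge0$ and $[a,a']$ is a $\Lambda$-barrier at $E$, then*
$$S(a')\le(1+\Lambda/\tau)^{-1}S(a).$$

*Proof.* Put $W(x)=\operatorname{Im}\big(u(x)\overline{u(x+1)}\big)$. The equation for $u$ gives $W(x-1)-W(x)=|u(x)|^2/\tau$ for $x\ge1$. Hence $W(x)=S(x+1)/\tau\ge0$ for $x\ge0$.

Let $\psi$ be a real solution of $H_\theta\psi=E\psi$, and put $w(x)=u(x+1)\psi(x)-u(x)\psi(x+1)$. Direct computation gives, for $x\ge1$,
$$w(x-1)=w(x)-\frac i\tau u(x)\psi(x),\qquad \operatorname{Im}\big(w(x)\overline{U(x)}\big)=-W(x)\Psi(x).$$
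It follows that
$$|w(x-1)|^2=|w(x)|^2+\tau^{-2}|u(x)|^2\psi(x)^2+2\tau^{-1}W(x)\psi(x)^2\ge|w(x)|^2 .$$
So for $0\le x<y$,
$$W(y)|\Psi(y)|\le|w(y)|\,|U(y)|\le|w(x)|\,|U(y)|\le|\Psi(x)|\,|U(x)|\,|U(y)| .$$
Take $x,y$ from the definition of a barrier, and choose $\psi\neq0$ with $|\Psi(y)|\ge\Lambda|\Psi(x)|$. Both $|U(x)|^2$ and $|U(y)|^2$ are at most $S(a)-S(a')$. Therefore
$$\frac\Lambda\tau S(a')\le\Lambda W(y)\le|U(x)|\,|U(y)|\le S(a)-S(a').\qquad\square$$

**Reductions.** If $\phi$ is supported in $[-r,r]$, then Cauchy–Schwarz and translation give
$$P^\phi_\theta(R+r,t)\le\sum_{|j|\le r}P^{\delta_0}_{\theta+j\alpha}(R,t).$$
The reflection $x\mapsto-x$ replaces $(V,\theta)$ by $(\check V,-\theta)$. By (2.1) it preserves $L$ and $\omega$. Shifts and reflection also preserve nonresonance. So it suffices to estimate
$$P^+(R,t)=\sum_{x\ge R}|(e^{-itH_\theta}\delta_0)(x)|^2 .$$

Put $B=2+\|V\|_\infty$, $K=Be^{b+1}$ and $\tau=1+t$. Since $H_\theta^j\delta_0$ is supported in $[-j,j]$,
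$$P^+(R,t)^{1/2}\le\sum_{j\ge R}\frac{(Bt)^j}{j!}\le e^{eBt-R}.$$
Consequently, for every $R\geq 0$,
$$M_{\theta,p}(t)\le R^p+C\tau^pP_\theta(R,t)+C. \tag{4.1}$$

Suppose that, for each $E\in[-K,K]$, the interval $[0,R]$ contains $m$ $\Lambda$-barriers with disjoint interiors. We claim that
$$P^+(R,t)\le C\tau^2(1+\Lambda/\tau)^{-m}+Ce^{-2bR}. \tag{4.2}$$
As in [DT2], write
$$e^{-itH_\theta}\delta_0=\frac1{2\pi i}\oint e^{-itz}(z-H_\theta)^{-1}\delta_0\,dz$$
over the rectangle with corners $\pm K\pm i/\tau$. On this contour $|e^{-itz}|\le e$. On the upper side, Lemma 8 and $S(0)\le\tau^2$ give $S(R)\le\tau^2(1+\Lambda/\tau)^{-m}$. The same bound holds on the lower side by complex conjugation. On the vertical sides, the Neumann series bounds the norm of the part of $(z-H_\theta)^{-1}\delta_0$ in $[R,\infty)$ by $\sum_{j\ge R}B^jK^{-j-1}\le e^{-bR}$. This proves (4.2).

**Proof of (1).** Let $\beta<sb$. For large $N$ we have $h(N)\le\beta+\varepsilon$. Proposition 7(a) and (4.2) with $m=1$ give
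$$P^+(2N,t)\le C\tau^3e^{-(sb-\beta-2\varepsilon)N}.$$
Thus $P_\theta(R,t)\le C\tau^3e^{-\mu R}$ for every $\mu<(sb-\beta)/2$. The sites with $|x|\ge(3+\varepsilon)\mu^{-1}\log t$ then contribute $o(1)$ to $M_{\theta,p}(t)$. Letting $\varepsilon\to0$ and $\mu\to(sb-\beta)/2$ gives the moment bound.

**Proof of (2).** For $\beta=\infty$ use (4.1). Otherwise let $sb\le\beta<\infty$, and fix $\gamma>1-sb/\beta$. Choose $0<\varepsilon<sb/4$ and $0<\eta<\gamma/2$ with
$$\gamma\beta\ge(1+2\eta)(\beta-sb+3\varepsilon).$$
Put $N=\lceil\tau^\gamma\rceil$. By (4.1), it suffices to prove that for large $t$,
$$P^+(2N,t)\le C\tau^3\exp(-c\tau^\eta). \tag{4.3}$$

Let $q=q_k<N\le q'=q_{k+1}$. If $h(N)\le sb-2\varepsilon$, then $[0,2N]$ is an $e^{\varepsilon N}$-barrier by Proposition 7(a), and (4.3) follows. Otherwise
$$N<q'e^{-(sb-2\varepsilon)q}\le e^{(\beta-sb+3\varepsilon)q}. \tag{4.4}$$
In particular $2N\le q'e^{-\varepsilon q}$. By Proposition 7(b), $[0,2N]$ contains $m=\lfloor N/q\rfloor\ge N/(2q)$ consecutive barriers of size $\Lambda=e^{(sb-\varepsilon)q}$.

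If $q\ge\tau^\eta$, one of these barriers already gives (4.3). Suppose $q<\tau^\eta$. By (4.4),
$$N\Lambda\ge N^{\beta/(\beta-sb+3\varepsilon)}\ge\tau^{1+2\eta}.$$
So both $m$ and $m\Lambda/\tau$ are at least $\tau^\eta/2$. Therefore
$$(1+\Lambda/\tau)^m\ge2^{m\min(1,\Lambda/\tau)}\ge2^{\tau^\eta/2},$$
and (4.2) gives (4.3).

**Proof of (3).** Use Proposition 7(a) with $s=1$ and $N=q_k$. Together with (4.1) and (4.2), it gives
$$M_{\theta,p}(t)\le Cq_k^p+C\tau^{p+3}e^{-bq_k/2}\qquad\text{for all }t\ge0 .$$
Take $t=\exp(bq_k/(2p+6))$.

In all three parts we have bounds valid for every $t\ge0$. Integrating them gives the statements for Abel averages. $\square$

## 5. Proof of Theorem 2

Only the lower bound remains. We use the separation of even and odd eigenvalues observed in [LW]. Theorem 1 lets us apply it in a finite box, so no localization hypothesis is needed.

The number $D=2B$ bounds $\|A(E,\cdot)^{\pm1}\|$ for $|E|\le B$. Set
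$$j=\Big\lfloor\frac{\log T}{3\log D}\Big\rfloor,\qquad \ell=\lceil(\log T)^2\rceil,\qquad\theta=-(j+\tfrac12)\alpha .$$
The potential and the box $I=[j+1-\ell,\,j+\ell]$ are symmetric about $j+\frac12$. Let $H_I$ be the restriction of $H_\theta$ to $I$, and let $\psi_t=e^{-itH_I}\delta_0$. Duhamel's formula and Theorem 1(1) give
$$\|e^{-itH_\theta}\delta_0-\psi_t\|\le\int_0^tP_\theta(\ell/2,t')^{1/2}dt'\le C(1+t)^{5/2}e^{-\mu\ell/4}.$$
The Abel average of this error tends to $0$ as $T\to\infty$.

Choose a real orthonormal eigenbasis of $H_I$ whose elements are even or odd about $j+\frac12$. Let $\Gamma=\mathbf 1_{x\le j}-\mathbf 1_{x>j}$. Its matrix elements between vectors of equal parity vanish. If $\varphi,\varphi'$ have opposite parity and eigenvalues $E,E'$, then
$$|E-E'|\ge|\langle\varphi,[H_I,\Gamma]\varphi'\rangle|=4|\varphi(j)\varphi'(j)|\ge2D^{-2j}|\varphi(0)\varphi'(0)| .$$
The last step uses $|\varphi(0)|\le\sqrt2D^j|\varphi(j)|$, which holds because $|\varphi(j+1)|=|\varphi(j)|$.

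The Abel average of $e^{it(E-E')}$ has modulus at most $2/(T|E-E'|)$. Expanding in the eigenbasis, we find that the Abel average of $\langle\psi_t,\Gamma\psi_t\rangle$ has modulus at most $(2\ell)^2D^{2j}/T=o(1)$. So the averaged probability of $\{x>j\}$ is $\frac12+o(1)$. Hence $\tilde M_{\theta,p}(T)\ge(\frac12-o(1))j^p$. $\square$

## 6. Proof of Theorem 3

### Transport from one Bloch wave

**Proposition 9.** *There are absolute constants $c_1,C_1>0$ with the following property. Let $H,H^0$ be Schrödinger operators with bounded real potentials $v,v^0$. Suppose $v^0$ is $q$-periodic and, for all $x$,*
$$|v(x)-v^0(x)|\le\frac{|x|}{qT},\qquad|v(x+q)-v(x)|\le\frac1T .$$
*Let $E_0\in\mathbb R$, and let $f$ satisfy*
$$H^0f=E_0f,\qquad f(x+q)=if(x),\qquad\sum_{x=1}^q|f(x)|^2=1 .$$
*Put $J=|\operatorname{Im}(f(x)\overline{f(x+1)})|$, which is independent of $x$. If $JT\ge C_1$, then the evolution of $\delta_0$ under $H$ satisfies*
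$$\tilde P(c_1qJT,\,T)\ge c_1|f(0)|^2 .$$

*Proof.* Put $\kappa=1/100$ and $m_0=\lfloor\kappa JT\rfloor$. We may assume $m_0\ge10$. Let $z=E+i/T$ with $|E-E_0|\le\kappa J$, and set $g(x)=z-E_0-v(x)+v^0(x)$. Then
$$|g(x)|\le3\kappa J\quad\text{for }|x|\le(m_0+2)q,\qquad|g(x+q)-g(x)|\le1/T. \tag{6.1}$$

*Step 1: Bloch coordinates.* Let $\Phi(x)$ be the real matrix with columns $\operatorname{Re}F(x)$ and $\operatorname{Im}F(x)$. Let $\varphi(x)$ be the row vector $(\operatorname{Re}f(x),\operatorname{Im}f(x))$. With $e_1=(1,0)^{\mathsf T}$ and $\mathcal R=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$, we have
$$|\det\Phi(x)|=J,\qquad|\Phi(x)^{-1}e_1|=|f(x)|/J,\qquad\Phi(x+q)=\Phi(x)\mathcal R .$$
The matrices $Z(x)=\Phi(x)^{-1}e_1\varphi(x)$ therefore satisfy $\sum_{x=1}^q\|Z(x)\|=1/J$.

Let $u$ be any solution of $Hu=zu$, and put $\xi_m=\Phi(0)^{-1}U(mq)$. For fixed $m$, the vectors $\zeta(x)=\Phi(x)^{-1}U(mq+x)$ satisfy
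$$\zeta(0)=\xi_m,\qquad \zeta(x)=\big(I+g(mq+x)Z(x)\big)\zeta(x-1),\qquad u(mq+x)=\varphi(x)\zeta(x-1). \tag{6.2}$$
Hence $\xi_{m+1}=Y_m(z)\xi_m$, where
$$Y_m(z)=\mathcal R\,\big(I+g(mq+q)Z(q)\big)\cdots\big(I+g(mq+1)Z(1)\big).$$
The matrix $Y_m(E)$, obtained by replacing $z$ with $E$, is real. It is conjugate to a transfer matrix, so it has determinant $1$. For $|m|\le m_0$, (6.1) and telescoping give
$$\|Y_m(E)-\mathcal R\|\le\tfrac12,\qquad\|Y_m(z)-Y_m(E)\|+\|Y_{m+1}(E)-Y_m(E)\|\le\frac C{JT}. \tag{6.3}$$

*Step 2: solutions do not decay over $m_0$ periods.* Put $\mathcal Q_m(\xi)=\operatorname{Re}\langle\mathcal R\xi,Y_m(E)\xi\rangle$ for $\xi\in\mathbb C^2$. By (6.3), $\frac12|\xi|^2\le\mathcal Q_m(\xi)\le\frac32|\xi|^2$. Every $Y\in SL_2(\mathbb R)$ satisfies $Y^{\mathsf T}\mathcal RY=\mathcal R$, so $Y_m(E)$ preserves $\mathcal Q_m$. Using (6.3) again,
$$\mathcal Q_{m+1}(\xi_{m+1})=\big(1+O(1/(JT))\big)\mathcal Q_m(\xi_m).$$
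If $C_1$ is large, it follows that $|\xi_m|\ge c|\xi_0|$ for $|m|\le m_0$.

The real vectors $\varphi(x)$ and $\varphi(x+q)=\varphi(x)\mathcal R$ are orthogonal and have length $|f(x)|$. Hence $\sum_{x=1}^{2q}|\varphi(x)\xi|^2=|\xi|^2$ for all $\xi\in\mathbb C^2$. By (6.1) and (6.2),
$$|\zeta(x)-\xi_m|\le(e^{6\kappa}-1)|\xi_m|\le|\xi_m|/10\qquad(0\le x\le2q).$$
The triangle inequality now gives
$$\sum_{x=1}^{2q}|u(mq+x)|^2\ge\tfrac14|\xi_m|^2\ge c|\xi_0|^2\qquad(|m|\le m_0). \tag{6.4}$$

*Step 3: the Green function.* Let $G=(H-z)^{-1}\delta_0$. Let $u^\pm$ be the solutions of $Hu=zu$ that agree with $G$ on $\pm x\ge0$. Then $U^+(0)-U^-(0)=e_1$, so $|\xi_0^\pm|\ge|f(0)|/(2J)$ for at least one sign. For that sign, sum (6.4) over $m_0/2\le\pm m\le m_0$. This gives
$$\sum_{|x|\ge m_0q/4}|G(x)|^2\ge c\,m_0|f(0)|^2/J^2 .$$
Parseval's identity states that
$$\tilde P(R,T)=\frac1{\pi T}\int_{\mathbb R}\sum_{|x|\ge R}\big|\big((H-E-i/T)^{-1}\delta_0\big)(x)\big|^2dE .$$
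Integrating over $|E-E_0|\le\kappa J$ yields $\tilde P(m_0q/4,T)\ge c\,m_0|f(0)|^2/(JT)\ge c'|f(0)|^2$. $\square$

### Choosing the Bloch wave

**Lemma 10.** *With $f$ and $J$ as above, $J\ge\min_x|F(x)|^2/(Cq)$, where $C$ depends only on a bound for $\|E_0-v^0\|_\infty$.*

*Proof.* Let $\eta=\min_x|F(x)|>0$. Of any two consecutive sites, one has $|f|\ge\eta/\sqrt2$. Since $|f|$ is periodic, there are such sites $x_0<\dots<x_r=x_0+q$ with gaps $1$ or $2$. The equation gives
$$|\operatorname{Im}(f(x)\overline{f(x+2)})|=|E_0-v^0(x+1)|\,J .$$
Thus $|\sin\arg(f(x_{l+1})/f(x_l))|\le CJ/\eta^2$ for each $l$. These arguments sum to $\pi/2$ modulo $2\pi$, and $|\sin|$ is subadditive. Hence $1\le CqJ/\eta^2$. $\square$

**Lemma 11.** *For every $\theta$, the spectral measure $\nu_\theta$ of $H_\theta$ and $\delta_0$ has support $\Sigma$.*

*Proof.* Let $I$ be an open interval with $\nu_\theta(I)=0$. The Borel transform $G$ of $\nu_\theta$ is analytic, real and strictly increasing on $I$. Moreover,
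$$-1/G(z)=z-V(\theta)+m_+(z)+m_-(z),$$
where $m_\pm$ are the Borel transforms of the spectral measures of the two half-line operators, for their cyclic vectors $\delta_{\pm1}$. Inside $I$, these measures are therefore supported on the zero set of $G$, which has at most one point. By Weyl's theorem, $H_\theta$ has no essential spectrum in $I$. So $I\cap\Sigma=\emptyset$. $\square$

**Proof of Theorem 3.** Put $r=1$ in part (1) and $r=2$ in part (2). We may assume $r\beta>L_*$. Fix $0<\gamma<1-L_*/(r\beta)$, and choose $\varepsilon>0$ with
$$\gamma<1-\frac{L_*+\varepsilon}{r\beta}.$$
Let $k\to\infty$ along a subsequence on which $q_k^{-1}\log q_{k+1}\to\beta$. Let $\alpha_k$ be the convergent with denominator $q=q_k$, and put
$$T=\frac{q_{k+1}}{1+\|V'\|_\infty},\qquad v(x)=V(\theta+x\alpha),\qquad v^0(x)=V(\theta+x\alpha_k).$$
By (2.2), these potentials satisfy the hypotheses of Proposition 9.

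Choose $E_*\in\Sigma$ with $L(E_*)=L_*$. Let $0\le\chi\le1$ be continuous with $\chi(E_*)=1$. Take its support inside the neighbourhood given by (F3) for $E_*$, $y=0$ and $\eta=\varepsilon$. By Lemma 11 and compactness, $\min_\theta\int\chi\,d\nu_\theta>0$.

The operator $H^0$ is self-adjoint on the $q$-dimensional space $\{f:f(x+q)=if(x)\}$. Let $(f_l,E_l)$ be its orthonormal eigenpairs. The probability measure $\sum_l|f_l(0)|^2\delta_{E_l}$ is supported in $[-B,B]$. For $n<q$, its $n$-th moment is $\langle\delta_0,(H^0)^n\delta_0\rangle$. For fixed $n$, this differs from the $n$-th moment of $\nu_\theta$ by $o(1)$, uniformly in $\theta$.

Polynomial approximation now gives $\sum_l|f_l(0)|^2\chi(E_l)\ge c$ for large $k$. So there is an eigenpair $(f,E_0)$ with
$$E_0\in\operatorname{supp}\chi,\qquad|f(0)|^2\ge c/q .$$
Let $\mathcal Z=\{x:|f(x)|=|f(0)|\}$, which contains $q\mathbb Z$. A matrix in $SL_2$ has the same norm as its inverse, so (F3) gives
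$$|F(x)|\ge cq^{-1/2}e^{-(L_*+\varepsilon)\operatorname{dist}(x,\mathcal Z)} . \tag{6.5}$$

In part (1), $\theta$ is arbitrary and $\operatorname{dist}(x,\mathcal Z)\le q/2$.

In part (2), fix an open arc $I\subset\mathbb T$. Since $\alpha_k\to\alpha$, there is $C_I$ such that, for large $k$, any $C_I$ consecutive multiples of $-\alpha_k$ meet the arc $\{2\theta:\theta\in I\}$. So we can choose $\theta\in I$ and $j\in\mathbb Z$, depending on $k$, with
$$2\theta+j\alpha_k\in\mathbb Z,\qquad|j-q/2|\le C_I .$$
Since $V$ is even, $v^0(j-x)=v^0(x)$. Thus $\overline{f(j-x)}$ is another normalized solution at $E_0$ with Floquet multiplier $i$. The monodromy matrix has the distinct eigenvalues $\pm i$, so this solution is a unimodular multiple of $f$. Hence $j+q\mathbb Z\subset\mathcal Z$, and $\operatorname{dist}(x,\mathcal Z)\le q/4+C_I$.

In both parts, (6.5) and Lemma 10 give
$$J\ge cq^{-2}e^{-(L_*+\varepsilon)q/r}.$$
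Since $q/\log T\to1/\beta$, for large $k$ we have $JT\ge C_1$ and $c_1qJT\ge T^\gamma$. Proposition 9 yields
$$\tilde P_\theta(T^\gamma,T)\ge c/q>(\log T)^{-2},\qquad\text{so}\qquad\tilde M_{\theta,p}(T)\ge T^{p\gamma}(\log T)^{-2}.$$
This proves (1).

For (2), consider the sets
$$\{\theta:\ \tilde P_\theta(T^\gamma,T)>(\log T)^{-2}\text{ for some }T>l\},\qquad l=2,3,\dots$$
They are open because $H_\theta$ is norm-continuous in $\theta$. We have just shown that they meet every arc. Intersecting over $l$ and over rational $\gamma\in(0,1-L_*/(2\beta))$ gives the required dense $G_\delta$ set. $\square$

## 7. Consequences and sharpness

**Proof of Corollary 4.** If $\omega\equiv1$ on $\Sigma$, then $b=L_*/2$, and the bounds of Theorems 1 and 3 coincide. For the almost Mathieu operator with $\lambda>1$, one has $L(E,y)=\log\lambda+2\pi|y|$ on $\Sigma$ [A]. Hence $\omega\equiv1$ and $L_*=\log\lambda$. $\square$

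**The dependence on the acceleration is optimal.** Let $V(\theta)=2\lambda\cos2\pi d\theta$, with $\lambda>1$ and $d\in\mathbb N$. Then $H_\theta$ is the almost Mathieu operator with frequency $d\alpha$ and phase $d\theta$. On $\Sigma$ we have $L=\log\lambda$ and $\omega=d$, so $b=\log\lambda/(2d)$.

Given $\beta_0\in(0,\infty)$, construct $\alpha$ by choosing its partial quotients in groups of three. Choose the first two in $[1,d]$ so that $q_{k-1}$ is coprime to $d$ and then $d\mid q_k$. Choose the third to be $\lceil e^{\beta_0q_k}\rceil$. Then $\beta(\alpha)=\beta_0$. Also $\beta(d\alpha)\ge d\beta_0$, because $\|(q_k/d)\,d\alpha\|<1/q_{k+1}$.

Theorem 3 at frequency $d\alpha$ gives $\tilde\sigma_\theta(p)\ge1-b/\beta_0$ for generic $\theta$, and $\tilde\sigma_\theta(p)\ge1-2b/\beta_0$ for every $\theta$. So neither the thresholds nor the exponents in Theorem 1 can be improved as functions of $L$, $\omega$ and $\beta$.

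**Packing dimension.** Guarneri and Schulz-Baldes [GS] proved that the upper packing dimension of $\nu_\theta$ is at most $\tilde\sigma_\theta(p)$. Every spectral measure $\nu$ of $H_\theta$ is absolutely continuous with respect to $\nu_\theta+\nu_{\theta+\alpha}$. Theorem 1 therefore gives $\dim_P^+\nu\le(1-b/\beta)_+$ for every phase. For the supercritical almost Mathieu operator and nonresonant $\theta$, it gives
$$\dim_P^+\nu\le(1-\log\lambda/\beta)_+ .$$
The bound in [JLT, Theorem 1.1], for $\alpha$-Diophantine phases, is $2(1-\log\lambda/\beta)_+$.

**What is not claimed.** At the endpoint $\beta=b$ we obtain only subpolynomial growth. The constant $6$ in Theorem 1 is not optimized. For an individual potential that is not even, or that has $\omega>1$ somewhere on $\Sigma$, our upper and lower exponents need not coincide.
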